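\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.6cm,right=2.7cm,top=2.9cm,bottom=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Widths in a conformal class]{Width--volume inequalities in a conformal class: the case of prescribed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study families $\{Z_y\}$ of $k$-dimensional surfaces in a closed $n$-manifold whose metric $g$ varies in a conformal class. For $2\le k\le n-1$ and any compact subanalytic family we construct a diffeomorphism $\Phi$, isotopic to the identity, such that
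$$
\sup_y\cH^k_g(\Phi(Z_y))\le C\Vol(M,g)^{k/n},
$$
where $C$ depends only on the family and the conformal class. There is no curvature assumption, and the statement is false for $k=1$. As a first consequence, the normalized Simon--Smith width is bounded on every conformal class of the three-sphere, so there is an embedded minimal two-sphere of area at most $C\Vol^{2/3}$. As a second, every closed manifold of dimension $n\ge3$ which is not aspherical contains a branched minimal two-sphere of area at most $C\Vol^{2/n}$. The proof rests on a decomposition of the volume into cubes and necks at all levels of concentration.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{9.5cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction and main results}

This paper deals with the width--volume inequality
\begin{equation}\label{WV}
W(g)\le C\Vol(M,g)^{k/n},\qquad g=\rho^2g_0,
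\end{equation}
where $(M,g_0)$ is a closed connected Riemannian $n$-manifold, $W(g)$ is a min-max value of the $k$-dimensional volume, and $C$ must not depend on the positive function $\rho$. Min-max values are volumes of minimal submanifolds, so \eqref{WV} makes the existence theorems for these quantitative. The problem is critical. The volume $\int_M\rho^n$ can concentrate at many points and scales, and along necks of any length.

Gromov \cite{Gr} proposed to view widths as nonlinear analogues of the eigenvalues of the Laplacian, for which conformal upper bounds are due to Korevaar \cite{Ko}. For sweepouts by cycles much is known. Guth \cite{G1} proved the width--volume inequality for open subsets of $\R^n$ and every $k$, and he treated families with many parameters in \cite{G2}. Balacheff and Sabourau \cite{BS} proved it for closed surfaces. For $k=n-1$, Glynn-Adey and Liokumovich \cite{GL} obtained \eqref{WV} in every conformal class, Sabourau \cite{Sa} independently treated nonnegative Ricci curvature, and Wang \cite{Wa} extended the conformal bound to the whole volume spectrum. Nabutovsky and Rotman \cite{NR} bounded the volume of minimal submanifolds through homological filling functions. As explained in \cite{GL}, the examples of Burago and Ivanov \cite{BI} show that for $n\ge3$ no constant works for all metrics.

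The conformal estimates of \cite{GL,Wa} are proved by cutting $M$ into pieces and adding up cycles. They give no control on the topology of the sweepout or of the resulting minimal hypersurface. Minimal surfaces of prescribed topology come from two more restrictive min-max schemes, which we recall. We write $\Diff_0(M)$ for the group of diffeomorphisms isotopic to the identity.

\begin{Prop}\label{MM}
\begin{itemize}
\item[$(1)$] (Simon--Smith \cite{Sm}, see \cite{CD,DP,Ke}.) Let $(M,g)$ be a closed orientable three-manifold and $f$ a Morse function whose regular level sets have genus at most $h$. The Simon--Smith width
$$
W_{SS}(f,g)=\inf_{\{\Phi_t\}}\ \sup_t\ \cH^2_g\big(\Phi_t(f^{-1}(t))\big),
$$
where $\{\Phi_t\}$ runs over smooth paths in $\Diff_0(M)$, is positive. It is the area, with multiplicities, of a closed embedded minimal surface whose components have Euler characteristic at least $1-2h$.
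\item[$(2)$] (Sacks--Uhlenbeck \cite{SU}.) Let $N$ be a closed Riemannian manifold and $F:S^l\to C^1(S^2,N)$ a continuous family which is not homotopic to a family of constant maps. Then $N$ contains a nonconstant branched minimal two-sphere of area at most $\max_y\frac12\int_{S^2}|dF_y|^2$.
\end{itemize}
\end{Prop}

The area bound in $(2)$ is read off from the proof in \cite{SU}. The $\alpha$-energy has a nonconstant critical point at a level not above its maximum on the family, and as $\alpha\to1$ these critical points converge or bubble.

For these schemes the known volume bounds need curvature assumptions. Marques and Neves \cite{MN} estimated the width of three-spheres of positive Ricci curvature in terms of the scalar curvature. Ambrozio and Montezuma \cite{AM} asked how large the Simon--Smith width of three-spheres of given volume can be within one conformal class, and found the sharp bound for conformally flat metrics of positive Ricci curvature. To our knowledge it has been open whether the supremum is finite, even in the round class. We also know of no bound of the form \eqref{WV} for the Sacks--Uhlenbeck spheres.

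We settle both finiteness questions by one theorem, which applies to families with any topology and any number of parameters. Give $M$ a compatible real analytic structure. We consider sets $Z\subset\R^D\times M$ such that
\begin{itemize}
\item[$(Z_1)$] $Z$ is compact and subanalytic;
\item[$(Z_2)$] each slice $Z_y=\{x\in M:(y,x)\in Z\}$ has dimension at most $k$.
\end{itemize}
Examples are the level sets of a nonconstant analytic function, the images of a compact analytic family of maps $S^k\to M$, and the family of all round $k$-spheres and points in $S^n$.

\begin{thm}\label{T1}
Let $2\le k\le n-1$ and let $Z$ satisfy $(Z_1)$ and $(Z_2)$. There is $C=C(M,g_0,Z)$ with the following property. For every continuous $\rho>0$ there is $\Phi\in\Diff_0(M)$ such that, for $g=\rho^2g_0$,
$$
\cH^k_g(\Phi(Z_y))\le C\Vol(M,g)^{k/n}\qquad\mbox{for all }y\in\R^D.
$$
\end{thm}

\begin{Rem}
The theorem is false for $k=1$. Any two points of $S^n$ lie on a great circle, so for every $\Phi$ the image of some great circle has length at least the diameter of $g$. A long thin cylinder with two caps is conformal to $S^n$, and it can have unit volume and arbitrarily large diameter.
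\end{Rem}

Our first application concerns embedded surfaces in dimension three.

\begin{thm}\label{T2}
Let $(M,g_0)$ be a closed orientable three-manifold of Heegaard genus $h$. There is $C=C(M,g_0)$ such that every smooth metric $g$ conformal to $g_0$ has a closed connected embedded minimal surface $\Sigma$ with
$$
\chi(\Sigma)\ge1-2h,\qquad \cH^2_g(\Sigma)\le C\Vol(M,g)^{2/3}.
$$
If $M=S^3\subset\R^4$, then $\Sigma$ is a sphere, and $W_{SS}(x_4,g)\le C\Vol(S^3,g)^{2/3}$.
\end{thm}

The second application holds in any codimension.

\begin{thm}\label{T3}
Let $n\ge3$.
\begin{itemize}
\item[$(1)$] If $\pi_m(M)\ne0$ for some $m\ge2$, then every smooth metric $g$ conformal to $g_0$ has a nonconstant branched minimal two-sphere of area at most $C(M,g_0)\Vol(M,g)^{2/n}$.
\item[$(2)$] If $N$ is any closed Riemannian manifold and $u:S^n\to N$ is smooth and not null-homotopic, then $N$ contains a nonconstant branched minimal two-sphere of area at most $C(n)\big(\int_{S^n}|du|^n\big)^{2/n}$.
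\end{itemize}
\end{thm}

Our constants are far from sharp, and we do not determine the value of the supremum in the question of \cite{AM}.

Several ingredients of the proof are known. Pushing a family onto a skeleton outside small sets in general position is Guth's version \cite{G1,G2} of the Federer--Fleming deformation \cite{FF}. Guth then uses cancellation of cycles, which is not available to us. We measure concentration by the radius at which a ball reaches a given mass, as in \cite{Li}, and the decomposition into annuli is in the spirit of \cite{Ko} and of bubble trees. The grid is positioned by an elementary form of the $L^p$-improving property of Radon transforms, see \cite{OS}. What we add is an iteration over all mass levels with control of multiplicities, in which necks are collapsed onto segments. A segment has no $k$-volume when $k\ge2$, and this is the only use of that hypothesis.

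Throughout, $C,C_i$ denote positive constants depending only on $M,g_0,k$ and $Z$. In particular they do not depend on $\rho$, on $y$, or on the parameters $\eps$ and $j$ introduced below. We write $a\approx b$ if $a/C\le b\le Ca$. The hypothesis $(Z_1)$ enters through dimension counting and the following finiteness theorem of Gabrielov.

\begin{lem}\label{Gab} (See \cite{BM}.)
The fibres of an analytic map, restricted to a compact subanalytic set, have a uniformly bounded number of connected components.
\end{lem}

The paper is organized as follows. In Section 2 we put a dyadic grid in general position with respect to $\rho$ and decompose $M$ into cubes and necks at each mass level. In Section 3 we deform the family by piecewise linear maps, approximate these by diffeomorphisms, and prove the three theorems.

\section{Decomposition of a conformal metric}

Embed $M$ analytically in $\R^\nu$, and let $\Pi$ be the nearest point projection onto $M$. Theorem \ref{T1} asserts that $\int_{\Phi(Z_y)}\rho^k\le C\|\rho\|_{L^n}^k$, and any two background metrics are comparable. So we may assume that $g_0$ is the induced metric and has diameter $1$. Let $d$ be its distance and $B(x,r)$ its open balls.

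Triangulate $M$ as the image under $\Pi$ of a rectilinear complex \cite{Wh}. A simplex with barycentric coordinates $t_0,\dots,t_n$ is the union of the sets $\{t_i=\max_lt_l\}$, and the ratios $t_l/t_i$ identify each of these with $[0,1]^n$. We call them the \emph{basic cubes}. They are glued isometrically along faces, and their coordinates extend analytically to slightly larger closed cubes. The words affine, piecewise linear (PL) and dyadic refer to these coordinates. We write $|x|$ for the maximum norm in these coordinates and $\ell(Q)$ for the side of a dyadic cube. All cubes are closed.

Let $\mu=\rho^n\,d\mathrm{vol}_{g_0}$, and normalize $\mu(M)=1$. For a number $\eps\in(0,\frac12]$, to be chosen in Proposition \ref{PL}, put
$$
m_j=\eps^j,\qquad R_j(x)=\sup\{r\le1:\mu(B(x,r))\le m_j\},\qquad j\ge0.
$$
The functions $R_j$ are positive, $1$-Lipschitz and decreasing in $j$. Moreover $R_0\equiv1$ and $\mu(B(x,R_j(x)))=m_j$.

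\subsection{Grids in general position}

For a $\nu\times\nu$ matrix $H$ and $b\in\R^\nu$, let
$$
\varphi_\omega(x)=\Pi(x+Hx+b),\qquad\omega=(H,b).
$$
We take $H$ and $b$ independent and uniformly distributed in fixed Euclidean balls about the origin, so small that $\varphi_\omega\in\Diff_0(M)$. There is $L\ge1$ such that, for all $\omega$ and all $x,x'$ in one basic cube,
\begin{equation}\label{bil}
L^{-1}|x-x'|\le d(\varphi_\omega(x),\varphi_\omega(x'))\le L|x-x'|.
\end{equation}
Put $r_j=R_j\circ\varphi_\omega$. Let $\cW_j$ be the family of maximal dyadic cubes $Q$ with $10L\ell(Q)\le\min_Qr_j$. These cubes tile $M$, and $\cW_{j+1}$ refines $\cW_j$. By maximality and \eqref{bil},
\begin{equation}\label{whit}
10L\ell(Q)\le r_j\le22L\ell(Q)\qquad\mbox{on }Q\in\cW_j .
\end{equation}
In particular each cube of $\cW_j$ meets at most $C$ others.

\begin{lem}\label{gen}
There is $\gamma=\gamma(n,k)\in(0,k/n)$ such that, for a suitable $\omega$ and all $j\ge0$:
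\begin{itemize}
\item[$(1)$] $\cH^k_g(\varphi_\omega(F))\le Cm_j^\gamma$ for every $k$-face $F$ of a cube of $\cW_j$;
\item[$(2)$] $r_{j+1}\ge C^{-1}m_{j+1}^2r_j$ on the boundary of every cube of $\cW_j$.
\end{itemize}
\end{lem}

\begin{proof}
The law of $\varphi_\omega(x)$ has density at most $C$. Let $t=d(x,x')>0$. The pair $(x+Hx+b,\,x'+Hx'+b)$ has density at most $Ct^{-\nu}$, and its entries are at distance at most $Ct$. Integrating over the fibres of $\Pi$, we find that the law of $(\varphi_\omega(x),\varphi_\omega(x'))$ has density at most $Ct^{-n}$ and is supported in $\{(\xi,\xi'):d(\xi,\xi')\le Ct\}$.

For a $k$-face $F$ of a dyadic cube of side $\ell$, define
$$
T_Fu(\omega)=\ell^{-k}\int_Fu(\varphi_\omega(x))\,dx .
$$
This operator is bounded from $L^1$ to $L^1$ and from $L^\infty$ to $L^\infty$, uniformly in $F$. Since $k<n$, the two-point estimate gives, for $u\ge0$,
$$
\mathbb E\,(T_Fu)^2\le C\ell^{-k}\iint_{d(\xi,\xi')\le C\ell}\frac{u(\xi)u(\xi')}{d(\xi,\xi')^{n-k}}\,d\xi\,d\xi' .
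$$
Fix $1<s<n/(n-k)$ and define $p_0<2$ by $2/p_0+1/s=2$. Young's inequality yields $\|T_F\|_{p_0\to2}\le C\ell^{n/2-n/p_0}$. Let $p=n/k$. Interpolating with one of the two trivial bounds, we obtain $q>p$ such that $\|T_F\|_{p\to q}\le C\ell^{n/q-k}$. There are at most $C\ell^{-n}$ faces of side $\ell$, so
\begin{equation}\label{mom}
\mathbb E\sum_{\ell(F)=\ell}\Big(\int_Fu\circ\varphi_\omega\Big)^q\le C\|u\|_{L^p}^q .
\end{equation}

Choose balls $B_i=B(\xi_i,R_j(\xi_i)/2)$ with bounded overlap such that the balls of half the radius cover $M$. They do not depend on $\omega$. If $Q\in\cW_j$, then by \eqref{whit} the set $\varphi_\omega(Q)$ lies in some $B_i$ with $\ell(Q)\approx R_j(\xi_i)$. Let $w_j$ be the largest of the volumes in $(1)$. We apply \eqref{mom} to $u=\rho^k1_{B_i}$ and the boundedly many relevant $\ell$, and get
$$
\mathbb E\,w_j^q\le C\sum_i\mu(B_i)^{q/p}\le Cm_j^{q/p-1}=Cm_j^{2\gamma q},\qquad\gamma:=\frac12\Big(\frac1p-\frac1q\Big).
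$$
Hence $\mathbb E\sum_j(w_j/m_j^\gamma)^q\le C$. With a suitable constant, $(1)$ holds for all $j$ with probability at least $3/4$.

For $t\le\frac12$, let $\mathcal N$ be the union of the balls $B(\varphi_\omega(x),t\,r_j(x))$ with $x$ on the boundary of a cube of $\cW_j$. If $\xi\in\mathcal N$, then for some dyadic $\ell\approx R_j(\xi)$ the point $\varphi_\omega^{-1}(\xi)$ lies in the $Ct\ell$-neighbourhood $G_\ell$ of the walls of the grid of mesh $\ell$. The set $G_\ell$ has volume at most $Ct$ and does not depend on $\omega$. Therefore
$$
\mathbb E\,\mu(\mathcal N)\le C\sum_\ell\int_{G_\ell}\mathbb E\big[(\rho^n1_{\{R_j\approx\ell\}})(\varphi_\omega(x))\big]dx\le Ct\sum_\ell\mu(\{R_j\approx\ell\})\le Ct .
$$
If $r_{j+1}(x)<t\,r_j(x)$ at some boundary point $x$, then $\mu(\mathcal N)\ge m_{j+1}$. This event has probability at most $Ct/m_{j+1}$. Taking for $t$ a small multiple of $m_{j+1}^2$ and summing over $j$, we see that $(2)$ also holds with probability at least $3/4$.
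\end{proof}

We fix this $\omega$ and \emph{replace $g$, $\mu$ and $d$ by their pullbacks under $\varphi_\omega$}. This does not affect the conclusion of Theorem \ref{T1}. From now on $r_j$ is $1$-Lipschitz for $d$, $\mu(B(x,r_j(x)))=m_j$, and $d$ is $L$-bilipschitz to the maximum norm on each basic cube.

\subsection{A neck decomposition lemma}

Let $\lambda=\lambda(n)$ be the constant of Lemma \ref{collapse} below, which is a purely Euclidean statement, and put $C_0=\max\{\lambda,2L^2\}$. For $0<a<b$ and a point $z$ of a basic cube, consider in the coordinates of that cube
$$
A=\{x:a<|x-z|<b\},\qquad A'=\{x:a/C_0\le|x-z|\le C_0b\}.
$$
We call $A$ a \emph{$j$-neck} if $A'$ lies in the interior of the basic cube and
\begin{equation}\label{neck}
\mu(A')\le m_j,\qquad\frac{|x-z|}{8L}\le r_j(x)\le2L|x-z|\quad\mbox{on }A'.
\end{equation}
There is no bound on $b/a$. However, by \eqref{whit} and \eqref{neck}, at most $C$ cubes of $\cW_j$ meet $A'\setminus A$.

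Given a family $\cA_j$ of disjoint $j$-necks, the \emph{regions of level $j$} are of two kinds: the cubes of $\cW_j$ which lie in no $A\in\cA_j$, and, for each $A\in\cA_j$, the union of the cubes of $\cW_j$ which lie in $A$. Necks containing no cube are discarded.

\begin{lem}\label{dec}
There are finite families $\cA_j$ of $j$-necks, with $\cA_0=\emptyset$, such that for $j\ge1$:
\begin{itemize}
\item[$(1)$] for each $A\in\cA_j$, the set $A'$ lies in the interior of a region of level $j-1$;
\item[$(2)$] no cube of $\cW_j$ meets two of the sets $A'$, $A\in\cA_j$;
\item[$(3)$] each region of level $j-1$ is a union of at most $C\eps^{-4}j$ regions of level $j$.
\end{itemize}
\end{lem}

\begin{proof}
We argue by induction and work in one region $\sigma$ of level $j-1$, viewed as a subset of $\R^n$. Write $r=r_j$. Let $z_0$ be the centre of the cube or of the neck which defines $\sigma$. The \emph{end lengths} of $\sigma$ are the side of that cube, or the two radii of that neck. Each point of $\partial\sigma$ lies on the boundary of a cube of $\cW_{j-1}$ whose side is comparable to an end length $e$. So Lemma \ref{gen}$(2)$ gives
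\begin{equation}\label{bd}
C^{-1}m_j^2\,e\le r(x)\le Ce\qquad\mbox{for }x\in\partial\sigma\mbox{ and some end length }e .
\end{equation}

{\bf Step 1.} We find a set $P$ of at most $1+\eps^{-1}$ points of the basic cube with
\begin{equation}\label{near}
d(x,P)\le4r(x)\qquad\mbox{for all }x\in\sigma .
\end{equation}
Let $E=\{x\in\sigma:4r(x)\le d(x,z_0)\}$. The region $\sigma$ and the balls $B(x,r(x))$, $x\in E$, all lie in one set of measure at most $m_{j-1}$. This set is $B(z_0,r_{j-1}(z_0))$ for a cube, and the enlarged neck otherwise, because $C_0\ge2L^2$. Choose $z_1,z_2,\dots$ successively, so that $z_i$ minimizes $r$ among the $x\in E$ with $d(x,z_l)\ge r(x)+r(z_l)$ for $1\le l<i$. The balls $B(z_i,r(z_i))$, $i\ge1$, are disjoint and have measure $m_j$, so there are at most $\eps^{-1}$ of them. For $x\in E$, the first $i\ge1$ with $d(x,z_i)<r(x)+r(z_i)$ satisfies $r(z_i)\le r(x)$. Thus $P=\{z_0,z_1,\dots\}$ satisfies \eqref{near}.

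{\bf Step 2.} We define the necks. Let $\mathcal S$ consist of the following positive numbers:
\begin{itemize}
\item the end lengths of $\sigma$;
\item the numbers $r(z)$ and $|z-z'|$, for $z,z'\in P$, $z\ne z'$;
\item for $z\in P$ and each positive multiple of $m_j$ not exceeding $\mu(\sigma)$, the first $t$ at which $\mu(\sigma\cap\{|x-z|\le t\})$ reaches that multiple.
\end{itemize}
Then $\#\mathcal S\le C\eps^{-2}$. Put $\Lambda=C_1m_j^{-2}$ with $C_1$ large. Let $\alpha<\beta$ be consecutive elements of $\mathcal S$ with $\beta>\Lambda^2\alpha$, and set $a=\Lambda\alpha$, $b=\beta/\Lambda$. Two points of $P$ are at distance at most $\alpha$ or at least $\beta$, so $|z-z'|\le\alpha$ is an equivalence relation on $\{z\in P:r(z)\le\alpha\}$. We choose one $z$ in each class, and keep $A=\{a<|x-z|<b\}$ if it meets $\sigma$.

Let $x\in A'\cap\sigma$. Then $r(x)\le\alpha+L|x-z|\le2L|x-z|$. Also $|x-z'|\ge|x-z|/2$ for all $z'\in P$, so \eqref{near} gives $r(x)\ge|x-z|/(8L)$. In particular
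$$
C^{-1}\Lambda\alpha\le r(x)\le C\beta/\Lambda .
$$
Each end length is at most $\alpha$ or at least $\beta$. For $C_1$ large, \eqref{bd} therefore shows that $x\notin\partial\sigma$. Since $A'$ is connected and meets $\sigma$, it lies in the interior of $\sigma$. No element of $\mathcal S$ lies in $[a/C_0,C_0b]$, so $\mu(A')\le m_j$. Thus $A$ is a $j$-neck and $(1)$ holds.

Suppose that $Q\in\cW_j$ meets two enlarged necks. By $(1)$ they come from the same $\sigma$. By \eqref{whit} and \eqref{neck}, both centres are at distance comparable to $\ell(Q)$ from the respective points of intersection. For $C_1$ large, the two necks then come from the same pair $\alpha<\beta$, and their centres are at distance at most $Cb<\beta$. So they coincide, which proves $(2)$.

{\bf Step 3.} We count the remaining cubes. Let $Q\in\cW_j$, $Q\subset\sigma$ and $x\in Q$. Take $z\in P$ with $d(x,z)\le4r(x)$, so that $r(z)\le5r(x)$. This shows that there are at most $C\eps^{-1}$ such cubes of each size, and that $C^{-1}\min\mathcal S\le\ell(Q)\le2\max\mathcal S$.

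Suppose that $C_2\Lambda\alpha\le\ell(Q)\le\beta/(C_2\Lambda)$ for consecutive $\alpha<\beta$ in $\mathcal S$, with $C_2$ large. Then $r(z)<\beta$, hence $r(z)\le\alpha$ and $d(x,z)\ge r(x)-\alpha\ge r(x)/2$. The $d$-diameter of $Q$ is at most $r(x)/10$, so all points of $Q$ are at distance comparable to $\ell(Q)$ from $z$. Thus $Q$ lies in the neck attached to the class of $z$.

Hence the cubes which lie in no neck have at most $C\eps^{-2}\log\Lambda\le C\eps^{-3}j$ different sizes. There are at most $C\eps^{-3}$ necks in $\sigma$, and $(3)$ follows.
\end{proof}

\section{Families with small volume}

\subsection{Piecewise linear deformations}

For a Lipschitz map $G:M\to M$ and a Borel set $U\subset Z_y$, let
$$
\cV(G,U)=\int_M\#\big(U\cap G^{-1}(x)\big)\,d\cH^k_g(x)
$$
be the volume of $G|_U$ counted with multiplicity. By the area formula it is the integral over $U$ of the Jacobian of $G$.

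By Lemma \ref{Gab}, in a slightly enlarged basic cube every affine subspace meets $Z_y$ in at most $C$ components. By $(Z_2)$, an affine map has finite fibres in $Z_y$ over $\cH^k$-almost every point, and these fibres have at most $C$ elements. So if $U$ lies in a basic cube and $G$ agrees on $U$ with an affine map into a basic cube, then
\begin{equation}\label{aff}
\cV(G,U)\le C\cH^k_g(G(U)),\qquad\cV(G,U)\le C(\max\rho)^k\big(\operatorname{diam}G(U)\big)^k .
\end{equation}
For the second bound, compose $G$ with the projections onto the coordinate $k$-planes. In the same way the $g_0$-volume of $Z_y$ is at most $C$. If $\psi$ is an affine function on an enlarged basic cube, the maps $(\psi,x_{i_2},\dots,x_{i_k})$ give
\begin{equation}\label{slab}
\int_{Z_y\cap\{|\psi|<t\}}\big\|d\psi|_{T_xZ_y}\big\|\,d\cH^k(x)\le Ct .
\end{equation}

We call a PL map $G:M\to M$ \emph{elementary} if it sends each basic cube, and each of its faces, into itself, and if
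$$
G_s=(1-s)\,\mathrm{id}+sG
$$
is a homeomorphism for $0\le s<1$. For maps of $\R^n$ or of a convex polytope we require only the last condition.

\begin{lem}\label{squeeze}
Let $F$ be a convex polytope combinatorially equivalent to a cube of dimension at most $n$. Let $p$ be a point of its relative interior, $0<\delta<1$ and $E=p+\delta(F-p)$. There is an elementary map $F\to F$ with at most $C(n)$ affine pieces which fixes $\partial F$ and sends $F\setminus E$ into $\partial F$.
\end{lem}

\begin{proof}
Take a barycentric subdivision of $\partial F$ and order its vertices. The part of $F\setminus E$ over each simplex is projectively a prism, and we give it the standard triangulation determined by the order. For $\delta\le\delta'\le1$, fix the outer vertices and map $E$ homothetically onto $p+\delta'(F-p)$. This defines a PL map which depends affinely on $\delta'$. It is the identity for $\delta'=\delta$, a homeomorphism for $\delta'<1$, and the required map for $\delta'=1$.
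\end{proof}

We call this map the \emph{squeeze} of $F$, and $E$ its \emph{exceptional set}. A neck is not convex, but after one convex part has been squeezed, the rest can be collapsed onto a segment. Write $x=(x',x_n)$.

\begin{lem}\label{collapse}
There is $\lambda=\lambda(n)>1$ with the following property. For $0<a<b$ let
$$
\Omega=\{a/\lambda\le|x|\le\lambda b\},\qquad\Delta=\{x\in\Omega:x_n\ge|x'|\}.
$$
There is a composition $S$ of at most $C(n)$ elementary maps of $\R^n$, each with at most $C(n)$ affine pieces, preserving $\Omega$ and fixing its complement, such that
$$
S(\Omega\setminus\operatorname{int}\Delta)\cap\{a<|x|<b\}\subset\{x'=0\}.
$$
\end{lem}

\begin{proof}
Let $\operatorname{med}$ denote the median of three numbers. Consider the maps $T^i(x)=x+v_i(x)e_i$, where
$$
v_n(x)=-\big(\min\{x_n+|x'|,\ 4|x'|-2x_n\}\big)_+,\qquad
v_i(x)=-\operatorname{med}\big(-(-x_n)_+,\ x_i,\ (-x_n)_+\big)\quad(i<n).
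$$
They are PL and positively homogeneous, and $\partial_iv_i\ge-1$. The map $T^n$ sends $\{x_n\le|x'|\}$ into $\{x_n\le-|x'|\}$, and $T^1\circ\dots\circ T^{n-1}$ sends the latter cone into the axis $\{x'=0\}$.

The maps $T^i_s=\mathrm{id}+sv_ie_i$ are homeomorphisms for $s<1$. For $0\le s\le1$ they vanish only at the origin, so $|T^i_s(x)|\ge c(n)|x|$. For a fine partition $\{s_l\}$ of $[0,1]$, write $T^i$ as the composition of the maps $T^i_{s_{l+1}}\circ(T^i_{s_l})^{-1}$. In this way $T^1\circ\dots\circ T^n$ becomes a composition of $N=N(n)$ PL maps of the form
$$
x\mapsto x+u(x)e_i,\qquad\partial_iu\ge-1,\qquad|u(x)|\le|x|/2 .
$$

Let $\zeta(x)=(\min\{|x|-a/\lambda,\ \lambda b-|x|\})_+$, and replace each $u$ by $\operatorname{med}(-\zeta,u,\zeta)$. Since $|\partial_i\zeta|\le1$, both displayed inequalities persist. Hence the new maps are elementary. They preserve $\Omega$ and fix its complement. Let $S$ be their composition, and take $\lambda=2^{N+1}$.

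Each factor changes $|x|$ by a factor of at most $2$, and the truncation has no effect where $2a/\lambda\le|x|\le\lambda b/2$. If $a<|S(x)|<b$, then $x$ and all its intermediate images lie in this range, so $S(x)=T^1\circ\dots\circ T^n(x)$. If moreover $x\notin\operatorname{int}\Delta$, then $x_n\le|x'|$, and $S(x)$ lies on the axis.
\end{proof}

\begin{lem}\label{few}
Let $G:M\to M$ be PL, and let $F_1,\dots,F_q$ be convex polytopes of dimension greater than $k$ in basic cubes. The exceptional sets $E_i\subset F_i$ can be chosen so that, for every $y$, the set $G(Z_y)$ meets at most $D$ of them.
\end{lem}

\begin{proof}
The set of $(x_0,\dots,x_D)\in M^{D+1}$ whose entries lie in a common slice $Z_y$ is compact and subanalytic, of dimension at most $D+(D+1)k<(D+1)(k+1)$. For any distinct $i_0,\dots,i_D$, its image under $G\times\dots\times G$ therefore meets $F_{i_0}\times\dots\times F_{i_D}$ in a compact null set. For almost every choice of centres $p_i\in F_i$, all the points $(p_{i_0},\dots,p_{i_D})$ avoid these sets. For small $\delta$, so do the products $E_{i_0}\times\dots\times E_{i_D}$.
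\end{proof}

\begin{Prop}\label{PL}
For a suitable $\eps=\eps(M,g_0,k,Z)$ there is a composition $\Theta$ of elementary maps such that $\cV(\Theta,Z_y)\le C$ for all $y$.
\end{Prop}

\begin{proof}
The tiling $\cW_j$ defines a cell complex: the open cell containing $x$ is the open face containing $x$ of a smallest cube of $\cW_j$ which contains $x$. The cells are convex. By \eqref{whit}, each cube is a union of at most $C$ cells. Let $K_j$ be the subcomplex formed by the cubes which lie in no $A\in\cA_j$, and let $K_j^{(i)}$ be its $i$-skeleton. By Lemma \ref{dec}$(2)$ and the remark after \eqref{neck}:
\begin{itemize}
\item each $A'$ meets at most $C$ regions of level $j$, and each region meets at most one $A'$;
\item each region of level $j$ meets at most $C$ cells of $K_j$.
\end{itemize}

{\bf Step 1.} We define $\Theta_0=\mathrm{id}$ and $\Theta_j=\Psi_j\circ\Theta_{j-1}$, where
$$
\Psi_j=B_{k+1}\circ\dots\circ B_n\circ S\circ B_\Delta .
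$$
Here $B_\Delta$ squeezes the frustum $\Delta\subset A'$ of each $A\in\cA_j$, and $S$ is the map of Lemma \ref{collapse} in each $A'$. Both are the identity elsewhere. The map $B_i$ squeezes each $i$-cell of $K_j$, is the identity on all other cells of dimension at most $i$, and is extended over the higher cells by coning from their centres. It preserves every closed cell. It is elementary, since coning commutes with linear interpolation and preserves homeomorphisms. The exceptional sets of $B_\Delta,B_n,\dots,B_{k+1}$ are chosen in this order by Lemma \ref{few}, with $G$ equal to the composition of all the preceding maps. The map $\Psi_j$ has three properties.

$(a)$ If the successive images of $x$ avoid the exceptional sets, then $\Psi_j(x)\in K_j^{(k)}\cup\Gamma_j$, where $\Gamma_j$ is a fixed polyhedron of dimension at most one. Indeed, $S(B_\Delta(x))$ lies on the axis of a neck or in $K_j$. In the second case each $B_i$ moves it into $K_j^{(i-1)}$.

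$(b)$ $\Psi_j$ fixes $K_l^{(k)}$ pointwise for $l<j$. This set lies in the $k$-skeleton of $\cW_j$, so each $B_i$ fixes it. It is disjoint from the interiors of the regions of level $l$, which by Lemma \ref{dec} contain all $A'$ with $A\in\cA_j$.

$(c)$ Each region of level $j$ splits into at most $C$ Borel sets, on each of which $\Psi_j$ agrees with an affine map and takes values in one region of level $j$. Indeed, $S\circ B_\Delta$ has at most $C$ affine pieces on $A'$ and preserves it. Each $B_i$ preserves every cube, has at most $C$ affine pieces on it, and is the identity on the cubes disjoint from $K_j$.

{\bf Step 2.} Fix $y$. Let $U_0=Z_y$. Let $U_j$ be the set of $x\in U_{j-1}$ such that the trajectory of $\Theta_{j-1}(x)$ under the factors of $\Psi_j$ passes through one of their exceptional sets. Let $a_j$ be the least number of Borel sets into which $U_j$ can be split so that each lies in a basic cube, and on each of them $\Theta_j$ agrees with an affine map and takes values in one region of level $j$. Since $r_0\equiv1$, we have $a_0\le C$.

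By Lemma \ref{few}, the trajectories of the points of $Z_y$ use at most $nD$ exceptional sets of $\Psi_j$. A point first moves within one $A'$, if at all, and afterwards stays in one cube. So $\Theta_{j-1}(U_j)$ is covered by at most $C$ regions of level $j$. By $(c)$,
$$
a_j\le C_3\,a_{j-1},
$$
where $C_3$ does not depend on $\eps$. We now fix $\eps\le\frac12$ with $C_3\eps^\gamma\le\frac12$.

{\bf Step 3.} Let $1\le j\le J$. By $(a)$, the map $\Theta_j$ sends $U_{j-1}\setminus U_j$ into $K_j^{(k)}\cup\Gamma_j$. The part sent into $\Gamma_j$ is mapped by $\Theta_J$ into a polyhedron of dimension at most one. Since $k\ge2$, it contributes no volume. On the other part $\Theta_J=\Theta_j$, by $(b)$.

By Lemma \ref{dec}$(3)$ and $(c)$, this other part splits into at most $C\eps^{-4}j\,a_{j-1}$ sets, each mapped affinely into the intersection of $K_j^{(k)}$ with one region. That intersection has volume at most $Cm_j^\gamma$, by Lemma \ref{gen}$(1)$. From \eqref{aff} we get
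$$
\cV(\Theta_J,U_{j-1}\setminus U_j)\le C\eps^{-4}j\,(C_3\eps^\gamma)^j\le C\eps^{-4}j\,2^{-j}.
$$

It remains to estimate the contribution of $U_J$. We have $r_J\le Cm_J^{1/n}/\min\rho$. By \eqref{whit} and \eqref{neck}, the same bound holds for the diameters of the regions of level $J$. The second inequality in \eqref{aff} gives
$$
\cV(\Theta_J,U_J)\le C\Big(\frac{\max\rho}{\min\rho}\Big)^k\big(C_3\eps^{k/n}\big)^J .
$$
Since $\gamma<k/n$, this is at most $1$ for some $J$ which depends on $\rho$ but not on $y$. Summing over $j$, we see that $\Theta=\Theta_J$ has the required property.
\end{proof}

\subsection{Approximation by diffeomorphisms}

\begin{lem}\label{smooth}
Let $\Theta$ be a composition of elementary maps. There is $\Phi\in\Diff_0(M)$ such that $\cV(\Phi,Z_y)\le\cV(\Theta,Z_y)+1$ for all $y$.
\end{lem}

\begin{proof}
The maps below are compositions of PL and smooth maps. They have one-sided directional derivatives $dG(x)v$ everywhere, and these obey the chain rule. Say that $G_l$ converges \emph{tamely} to a PL map $G$ if the $G_l$ are uniformly Lipschitz, $G_l\to G$ uniformly, and there is a rectilinear triangulation with the following property:
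$$
dG_l(x_l)v_l\to dG(x)v
$$
whenever $(x_l,v_l)\to(x,v)$ in $TM$ and $v$ is tangent to the open simplex containing $x$.

Take a triangulation on whose simplices $G$ is affine. The differentials of $G$ on the $n$-simplices containing $x$ all agree on such vectors $v$. Consequently the following sequences converge tamely to $G$:
\begin{itemize}
\item the constant sequence $G$;
\item the maps $G_{s_l}$ with $s_l\to1$, if $G$ is elementary;
\item the mollifications of $G$, obtained by convolving in charts, patching in $\R^\nu$ and applying $\Pi$, whose differentials are averages of nearby differentials of $G$ up to a vanishing error.
\end{itemize}
Tame convergence is preserved under composition. To see this, refine the first triangulation so that the first limit map sends each open simplex affinely into an open simplex of the second.

{\bf Claim:} if $G_l\to G$ tamely, then $\sup_y|\cV(G_l,Z_y)-\cV(G,Z_y)|\to0$.

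Let $y_l$ be any sequence. Let $V_l$ be the measure on the bundle of tangent $k$-planes obtained from $\cH^k_{g_0}$ on $Z_{y_l}$ through $x\mapsto(x,T_xZ_{y_l})$. The masses are bounded, so along a subsequence $V_l\to V$ weakly. If an affine function $\psi$ vanishes on a simplex $\tau$, then \eqref{slab} passes to the limit and shows that $d\psi|_T=0$ for $V$-almost every $(x,T)$ with $x\in\tau$. Hence for $V$-almost every $(x,T)$ the plane $T$ is tangent to the open simplex containing $x$. At such pairs the Jacobians satisfy $JG_l(x_l,T_l)\to JG(x,T)$ whenever $(x_l,T_l)\to(x,T)$. They are uniformly bounded, so
$$
\cV(G_l,Z_{y_l})=\int JG_l\,dV_l\to\int JG\,dV .
$$
The constant sequence gives the same limit for $\cV(G,Z_{y_l})$. This proves the claim.

Now replace each elementary factor $G$ of $\Theta$ by $G_s$, with $s<1$ close to $1$. By the claim, all volumes change by less than $\frac12$. For a fine partition $\{s_i\}$ of $[0,s]$, the map $G_s$ is the composition of the PL maps $G_{s_{i+1}}\circ G_{s_i}^{-1}$. These preserve the basic cubes, and they are uniformly close to the identity together with their differentials. Their mollifications are therefore $C^1$-close to the identity, so they belong to $\Diff_0(M)$. By the claim again, the composition $\Phi$ of sufficiently fine mollifications changes all volumes by less than another $\frac12$.
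\end{proof}

\noindent{\bf Proof of Theorem \ref{T1}.}
By scaling $\rho$ we may assume that $\Vol(M,g)=1$. Proposition \ref{PL} and Lemma \ref{smooth} give $\Phi\in\Diff_0(M)$ such that every $\Phi(Z_y)$ has volume at most $C$ in the metric $\varphi_\omega^*g$. Then $\varphi_\omega\circ\Phi$ is the required diffeomorphism.
\hfill$\Box$

\subsection{Minimal surfaces with controlled topology}
\mbox{}\medskip

\noindent{\bf Proof of Theorem \ref{T2}.}
There is a Morse function $f$ on $M$ with exactly $h$ critical points of index one. After a $C^2$-small perturbation it is analytic. On $S^3$ we take $f=x_4$. The regular level sets of $f$ have genus at most $h$, and $Z=\{(t,x):f(x)=t\}$ satisfies $(Z_1)$ and $(Z_2)$ with $k=2$. Using the diffeomorphism of Theorem \ref{T1} as a constant path, we obtain
$$
W_{SS}(f,g)\le C\Vol(M,g)^{2/3}.
$$
Let $\Sigma$ be a component of the minimal surface given by Proposition \ref{MM}$(1)$. In $S^3$ it is orientable and $\chi(\Sigma)\ge1$, so it is a sphere.
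\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{T3}.}
In case $(1)$, let $N=(M,g)$, let $u$ be the identity, and fix an essential map $S^m\to M$. In case $(2)$, let $M$ be the round sphere $S^n$, let $m=n$, and take the identity as the map $S^m\to M$. In both cases choose an analytic map $f:S^{m-2}\times S^2\to M$ homotopic to the composition
$$
S^{m-2}\times S^2\to S^{m-2}\wedge S^2=S^m\to M .
$$
This choice does not depend on $g$ in case $(1)$, or on $u$ and $N$ in case $(2)$. The family $y\mapsto u\circ f_y$ represents a nonzero element of $\pi_{m-2}(\Omega^2N)=\pi_m(N)$. As in \cite{SU}, it is therefore not homotopic to a family of constant maps.

The sets $Z_y=f_y(S^2)$ satisfy $(Z_1)$ and $(Z_2)$ with $k=2$. By Lemma \ref{Gab}, $\cH^2$-almost every point has at most $C$ preimages under $f_y$. Apply Theorem \ref{T1} with $\rho=|du|+\|du\|_{L^n}$. The smooth maps $F_y=u\circ\Phi\circ f_y$ form a family homotopic to $u\circ f_y$, and
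\begin{equation}\label{area}
\operatorname{Area}(F_y)\le C\int_{\Phi(Z_y)}\rho^2\,d\cH^2_{g_0}\le C\Big(\int_M|du|^n\Big)^{2/n}.
\end{equation}
In case $(1)$ the right-hand side is $C\Vol(M,g)^{2/n}$.

We pass from area to energy as Colding and Minicozzi do in \cite{CM}. For $\delta>0$ consider the metrics $h_y=F_y^*g_N+\delta g_{S^2}$. Let $\psi_y:(S^2,g_{S^2})\to(S^2,h_y)$ be the orientation preserving conformal diffeomorphism which fixes three given points. It depends continuously on the metric in the $C^\infty$ topology \cite{AB,EE}. Deforming $h_y$ linearly to $g_{S^2}$ shows that the family $F_y\circ\psi_y$ is homotopic to $F_y$. Moreover
$$
\frac12\int_{S^2}|d(F_y\circ\psi_y)|^2\le\operatorname{Area}(S^2,h_y),
$$
and the right-hand side tends to $\operatorname{Area}(F_y)$ uniformly in $y$ as $\delta\to0$. Both assertions now follow from \eqref{area} and Proposition \ref{MM}$(2)$.
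\hfill$\Box$

\end{document}
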